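\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ph}{\varphi}
\newcommand{\ma}{\mathcal}
\newcommand{\ol}{\mathcal{O}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathcal{N}_1}
\newcommand{\Nu}{\mathcal{N}^1}
\newcommand{\NE}{\operatorname{NE}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\de}{\partial}
\newcommand{\w}{\widetilde}
\newcommand{\wi}{\widehat}

\title[Fano $n$-folds with $b_2>2n$]{Fano $n$-folds with $b_2>2n$ and no small contractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth, complex Fano $n$-fold with Picard number $\rho>2n$ and no small elementary contraction has a direct factor which is either a del Pezzo surface with $\rho\geq5$, or the blow-up of a cubic $4$-fold along eight planes. In particular it is a product if $n\geq5$, and it has a del Pezzo factor if $\rho>9n/4$; the constant $9/4$ is optimal. The proof is based on the derivatives of the volume polynomial along exceptional divisors.
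\end{abstract}

\maketitle

\section{Introduction}
\noindent A smooth, complex Fano variety $X$ whose Picard number $\rho_X=b_2(X)$ is large with respect to its dimension is expected to be a product. In dimension $4$ this is a theorem of Casagrande: if $\rho_X>12$, then $X$ is a product of del Pezzo surfaces \cite[Theorem 1.1]{32}. That paper treats the $4$-folds without small elementary contractions, the others being covered by \cite{small}. The bound was then lowered in \cite{CS} and \cite{towards}, with the following outcome.

\begin{thm}[\cite{towards}, Theorems 1.1 and 1.2]\label{known}
Let $X$ be a smooth Fano $4$-fold which is not a product of surfaces. Then $\rho_X\leq9$. If $\rho_X=9$ and $X$ has no small elementary contraction, then $X$ is the successive blow-up of a cubic $4$-fold, with at most ordinary double points, along eight planes meeting pairwise in a point.
\end{thm}

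We refer to the latter Fano $4$-folds as \emph{blow-ups of a cubic along eight planes}. Secci has shown that they exist \cite[Theorem 1.1]{secci}. Our result extends the case without small contractions to every dimension, and says that no further exceptions appear.

\begin{thm}\label{main}
Let $X$ be a smooth Fano $n$-fold with no small elementary contraction, and with $\rho_X>2n$. Then $X\cong Z\times T$, where $T$ may be a point, and $Z$ is either a del Pezzo surface with $\rho_Z\geq5$, or the blow-up of a cubic $4$-fold along eight planes.
\end{thm}

Nothing is assumed on the divisorial contractions of $X$. Their fibers may jump, their targets may be singular, and several of them may share the exceptional divisor. The powers of the del Pezzo surface of degree $6$ show that the bound $2n$ is sharp for every even $n$.

\begin{corollary}\label{cor}
Let $X$ be a smooth Fano $n$-fold with no small elementary contraction.
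\begin{enumerate}[$(a)$]
\item If $n\geq5$ and $\rho_X>2n$, then $X$ is a product.
\item If $\rho_X>9n/4$, then $X\cong S\times T$ with $S$ a del Pezzo surface.
\item We have $\rho_X\leq9n/2$ for $n$ even, and $\rho_X\leq(9n-7)/2$ for $n$ odd. Equality holds exactly for the products of del Pezzo surfaces of degree $1$, with one more factor $\pr^1$ when $n$ is odd.
\end{enumerate}
\end{corollary}

For $n=4$ the bound in $(b)$ is that of Theorem \ref{known}, and the powers of Secci's $4$-fold show that it is optimal whenever $4$ divides $n$. The bound $9n/2$ is conjectured for all smooth Fano varieties, see for instance \cite[Remark 12]{AN}. Our method does not apply in the presence of small contractions, and we do not know whether $(b)$ and $(c)$ hold in that case when $n\geq5$.

\medskip

The del Pezzo factors will come from the \emph{Lefschetz defect} $\delta_X$, the maximal dimension of a space of divisor classes that are numerically trivial on one prime divisor of $X$.

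\begin{thm}[\cite{codim}, Theorem 1.1]\label{codim}
If $X$ is a smooth Fano variety with $\delta_X\geq4$, then $X\cong S\times T$, where $S$ is a del Pezzo surface with $\rho_S\geq5$.
\end{thm}

So let $\delta_X\leq3$. We look for a contraction $X\to B$ such that the Picard number drops by at most $2\dim B$ in passing to the generic fiber, and then proceed by induction. We take a base $B$ of minimal dimension all of whose extremal rays are divisorial.

In \cite{32} the image of an exceptional divisor is shown to be a del Pezzo surface, by means of the adjacent extremal rays. In higher dimension one would have to intersect several exceptional divisors, and these intersections can be reducible or of excess dimension. We replace them by derivatives of the volume polynomial $f(x)=x^{\dim B}$. The derivative of $f$ along an exceptional divisor is divisible by the class of the contracted curves. We differentiate along a sequence of such divisors, and each step lowers the degree by more than the number of independent rays that it contracts. If $\rho_B$ is large, the sequence has to stop early. We show that the remaining intersection numbers then come from a Lorentzian quadratic form of rank at most $9$. Going backwards, we find that $B$ has dimension $4$ and Picard number $9$, and finally that this gives a factor of $X$.

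Several ingredients come from earlier work. The oriented graph of divisorial rays is the one of Nikulin's diagram method \cite{nikulin}. Special contractions are introduced in \cite{fibrations}, and the use of generic fibers follows \cite{towards}. Lemma \ref{exit} is a numerical version of the study of $\pr^1$-bundles meeting disjoint divisors in \cite{codim}. The argument with quadrilaterals in Proposition \ref{lattice} is standard for right-angled reflection groups, see \cite{PV}.

\medskip

After the preliminaries in \S\ref{prel}, we study the volume polynomial in \S\ref{volume} and choose the base $B$ in \S\ref{base}. The quadratic form is constructed in \S\ref{form} and bounded in \S\ref{rank}. Theorem \ref{main} is proved in \S\ref{final}.

\subsection{Notation}
\noindent We use freely the Minimal Model Program and the theory of Mori dream spaces \cite{KM,HK,BCHM}.

Besides complex varieties, we consider the generic fibers of the contractions of a complex Fano variety. These are smooth Fano varieties over a function field $\Bbbk$, whose algebraic closure is isomorphic to $\C$. Their contractions are induced by contractions of the complex variety, so the usual theory applies to them. Prime divisors, extremal rays, Picard numbers and the Lefschetz defect are taken over $\Bbbk$.

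Let $B$ be a $\Q$-factorial target of a contraction of a smooth Fano variety. We regard the classes in $\N(B)$ as linear forms on $\Nu(B)$. A \emph{face} is a face of $\NE(B)$, and a \emph{ray} is an extremal ray. The contraction of a face $G$ is $B\to B_G$; we call $G$ \emph{birational} or \emph{of fiber type} accordingly. A prime divisor is \emph{horizontal} for $G$ if it dominates $B_G$, and \emph{vertical} otherwise. We write $L\perp G$ if the divisor class $L$ vanishes on $G$.

A face $G^+\supset G$ of dimension $\dim G+1$ is \emph{adjacent} to $G$, and so are the rays of $G^+$ not in $G$. For faces $F\subset H$, we denote by $H/F$ the image of $H$ in $\N(B_F)$. A set of divisors \emph{separates} a cone if these divisors have no common zero in its linear span, except $0$.

A class in $\N(B)$ is \emph{movable} if it is non-negative on every effective divisor. A face is of fiber type if and only if it contains a non-zero movable class, and its vertical divisors vanish on such classes.

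For a divisorial ray $R$ we denote by $t_R$ a generator, by $E_R$ the exceptional divisor, and by $d_R$ the dimension of the general fiber of $E_R$ over its image. For rays called $R_i$ or $R'$ we write $t_i,E_i,d_i$ or $t',E',d'$. Note that $E_R$ is the only prime divisor negative on $R$. The \emph{divisors of} a set $I$ of divisorial rays are the $E_R$ for $R\in I$, and $V_I\subset\Nu(B)$ is their linear span.

We draw an arrow
$$R\to R'\quad\text{if}\quad t_{R'}(E_R)\neq0.$$
Two rays \emph{commute} if there is no arrow between them. The set $I$ is \emph{rooted} at $R_0\in I$ if each of its rays has an oriented path in $I$ to $R_0$, and \emph{strongly connected} if it is rooted at each of its rays. A \emph{sink} of $I$ is a non-empty strongly connected subset with no arrow to the rest of $I$.

\section{Preliminaries}\label{prel}
\noindent A variety $B$ as above has no small elementary contraction if and only if its movable divisors are nef. This property passes to direct factors, and to generic fibers, because a movable divisor on the generic fiber is the restriction of a movable divisor.

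A contraction $\ph\colon B\to W$ is \emph{special} if $W$ is $\Q$-factorial and every prime divisor of $B$ maps onto $W$ or onto a divisor. We allow the identity and the constant map. Elementary contractions of fiber type are special. Assume that $B$ has no small elementary contraction. Then the same holds for the target of a special contraction. Moreover every contraction $B\to Y$ factors as $B\to W\to Y$ with $B\to W$ special and $W\to Y$ birational \cite[Proposition 2.13]{fibrations}; we call $W$ the \emph{special model} of $Y$.

We will use Zariski's lemma as follows. Let $\ph$ be special, $\Delta\subset W$ a prime divisor, and $D_a$ the components of $\ph^*\Delta$. Then each $D_a$ vanishes on the contracted rays whose locus is not among the $D_a$, and a $\ph$-nef combination of the $D_a$ is a multiple of $\ph^*\Delta$.

\begin{lemma}\label{delta}
Let $X$ be a smooth complex Fano variety with no small elementary contraction, and $X_\eta$ the generic fiber of a contraction of $X$. If $\delta_X\leq3$, then $\delta_{X_\eta}\leq3$.
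\end{lemma}
\begin{proof}
Suppose that $\Lambda\subset\Nu(X_\eta)$ has dimension $4$ and is trivial on a prime divisor, and let $D$ be a geometric component of this divisor. By Theorem \ref{codim}, the geometric generic fiber is a product of surfaces and of a variety with $\delta\leq3$. Given a decomposition in two factors, write $D\equiv D_1+D_2$ and $L=L_1+L_2$ for $L\in\Lambda$. From $D\cdot L=0$ we get $D_1\otimes L_2+L_1\otimes D_2=0$. If $D_1$ and $D_2$ are both non-zero, the solutions form at most a line. It follows that $D$ and $\Lambda$ come from one factor, which is a surface $S$.

There is $L\in\Lambda$ with $L^2\not\equiv0$, and $\Nu(S)=\{L'\,|\,L'\cdot L^2\equiv0\}$ is Galois invariant. Hence so is the set of the rays on which $\Nu(S)$ is non-trivial, and the projection along $S$ is defined over $\Bbbk$. Thus $X$ has a contraction whose generic fiber is a del Pezzo surface $\Sigma$. We have $\rho_\Sigma\geq5$, because $\Lambda$ and $-K$ restrict to independent classes.

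The surface $\Sigma$ has a conic bundle (compare \cite[\S1]{towards}). Indeed by Meyer's theorem it has an integral isotropic class, which the reflections in the exceptional divisors move into the nef cone. We get a special contraction $\psi\colon X\to Y$ of relative dimension $1$, and three prime divisors $\Delta_i\subset Y$ with $\psi^{-1}(\Delta_i)=E_i\cup\wi E_i$. Each of these six divisors is the locus of a ray contracted by $\psi$.

The $\Delta_i$ are pairwise disjoint, as in \cite[\S3]{fibrations}. Indeed a fiber over $\Delta_1\cap\Delta_2$ contains a curve in the ray of $E_1$. This curve lies in $E_2$ or in $\wi E_2$, so the fiber has dimension at least $2$. Then $\psi^{-1}(\Delta_1\cap\Delta_2)$ would contain a divisor, whereas $\psi$ is special.

Contracting $E_1\cap\Sigma$ gives a del Pezzo surface with $\rho\geq4$, whose rays are all birational; one of them is positive on the conic class. It gives a divisorial ray $R'$ of $X$ with $t'(E_1)=0$ and $t'(E_2+\wi E_2)>0$. A curve in $R'$ meeting $E_1$ would lie in $E_1$ and meet $E_2\cup\wi E_2$. So the independent divisors $E_2,\wi E_2,E_3,E'$ are disjoint from $E_1$, and $\delta_X\geq4$.
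\end{proof}

Until the end of \S\ref{rank}, $X$ is a smooth Fano variety over $\Bbbk$ with no small elementary contraction, $\ph\colon X\to B$ is special, and $m:=\dim B$. For a prime divisor $\Delta\subset B$, let $v_\Delta+1$ be the number of components of $\ph^*\Delta$. We call $\Delta$ \emph{marked} if $v_\Delta>0$. By \cite[Corollary 2.16]{fibrations}, the generic fiber $X_\eta$ satisfies
\begin{equation}\label{kappa}
\rho_X-\rho_{X_\eta}=\kappa(B):=\rho_B+\sum_\Delta v_\Delta.
\end{equation}
For a divisorial ray $R$ and a face $G$ of $B$ we set
$$v(R):=\sum_{t_R(\Delta)>0}v_\Delta,\qquad |G|:=\dim G+\sum_{\Delta\not\perp G}v_\Delta.$$
Let $\w R$ be a ray of $X$ mapping onto $R$. It is divisorial, and $\ph(E_{\w R})=E_R$.

\begin{lemma}\label{sweep}
We have $d_R\geq d_{\w R}+v(R)$.
\end{lemma}
\begin{proof}
Let $D_a$ be the components of the divisors $\ph^*\Delta$, for $\Delta$ marked and positive on $R$. Let $U$ be the set of the rays contracted by $\ph$ whose divisor is some $D_a$. Since these $\Delta$ differ from $E_R$, the divisor $E_{\w R}$ vanishes on $U$.

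The set $U\cup\{\w R\}$ is rooted at $\w R$. Indeed, take the part of $\ph^*\Delta$ supported on the components whose rays have a path to $\w R$. It is non-zero and $\ph$-nef, so it equals $\ph^*\Delta$. We number this set as $R_0=\w R,R_1,\dotsc,R_j$, so that each $R_i$ with $i>0$ has an arrow to an earlier ray.

Let $D$ be the normalization of a geometric component of $E_{\w R}$, and $\Phi$ a component of a general fiber of $D\to E_R$; it has dimension $e:=\dim X-m$. The $D_a$ and the divisors from $B$ are trivial on $\Phi$. By Zariski's lemma the pairing between $U$ and the $D_a$ has rank $v(R)$. Thus $R_0,\dotsc,R_j$ span at least $1+v(R)$ dimensions modulo the classes of curves in $\Phi$.

Let $q_i\colon D\dashrightarrow Q_i$ be the quotient by chains of curves with class in $R_0\cup\dots\cup R_i$. It is a proper morphism on an open subset, and its general fibers are the equivalence classes \cite[IV.4.16]{kollar}. For $i>0$ the preimage of $E_i$ in $D$ is covered by curves in $R_i$, because $t_i(E_{\w R})=0$. Following the arrows, we see by induction that the general fiber of $q_i$ contains a curve in $R_i$.

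Let $W_i$ be the closure of the union of the fibers of $q_i$ through the general points of $\Phi$. The $W_i$ are irreducible and increasing, and $\dim W_0=e+d_{\w R}$. Moreover $W_i$ is contained in a set obtained from $\Phi$ by finitely many saturations under the contractions of $R_0,\dotsc,R_i$. So its curves lie in the span of these rays and of the curves in $\Phi$. Hence $W_{i-1}\subsetneq W_i$ for at least $v(R)$ values of $i$. On the other hand $W_j$ lies in a general fiber of $D\to B_R$, which has dimension $e+d_R$.
\end{proof}

We call $R$ \emph{thin} if $d_R=1+v(R)$. In particular a ray with $d_R=1$ is thin and has $v(R)=0$. If $R$ is thin, then $d_{\w R}=1$, and a general geometric fiber $C$ of $E_{\w R}$ has $E_{\w R}\cdot C=K_X\cdot C=-1$. In this case we choose $t_R:=\ph_*[C]$.

\begin{lemma}\label{thin}
\begin{enumerate}[$(a)$]
\item An unmarked prime divisor of $B$ is Cartier, with reduced pull-back.
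\item Let $R_1,\dotsc,R_j$ be thin rays with unmarked divisors. Then the $t_i$ are integral on these divisors, and $t_i(E_i)=-1$. If $t_{i+1}(E_i)>0$ for every $i$ modulo $j$, then $t_1+\dots+t_j$ is movable. Hence no birational face contains such a \emph{thin cycle}.
\item If $d_R=1$ and $E_R$ is unmarked, then $t_R(-K_B)=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The prime divisor of $X$ over an unmarked divisor is $\ph$-trivial, so it is the pull-back of a Cartier divisor. This gives $(a)$, and $(b)$ follows.

For $(c)$, let $\Gamma$ be a general geometric fiber of $E_R\to B_R$. Over a neighborhood of $\Gamma$ the fibers of $\w R$ have dimension at most $1$, so $E_{\w R}$ is smooth there \cite[Theorem 4.1]{AW}. Since $E_{\w R}=\ph^*E_R$ and $R^1\ph_*\ol_X=0$, we have $\ph_*\ol_{E_{\w R}}=\ol_{E_R}$, and $E_R$ is normal near $\Gamma$. Therefore $\Gamma\cong\pr^1$, and $E_R$ and $B$ are smooth along $\Gamma$. From $t_R(E_R)=-1$ we get $t_R=[\Gamma]$, and we conclude by adjunction.
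\end{proof}

\begin{lemma}\label{convex}
Let $I$ be a non-empty set of divisorial rays of $B$.
\begin{enumerate}[$(a)$]
\item Either the cone generated by $I$ contains a non-zero movable class, or some effective combination of the divisors of $I$ is negative on every ray of $I$.
\item Let $\ma C$ be a pointed cone in a quotient of $\N(B)$, generated by the non-zero images of some rays, including those of $I$. Assume that the divisors of $I$ define linear forms on the quotient, which vanish on the other generators and are positive at some $\gamma_0\in\ma C$.

Then $\ma C$ has a face which is separated by the divisors of $I$ and contains no generator outside $I$. Moreover this face contains the image of a movable class $\gamma$ with $\gamma(E_R)=\gamma_0(E_R)$ for every $R\in I$.
\end{enumerate}
\end{lemma}
\begin{proof}
A non-negative combination of rays of $I$ is movable if it is non-negative on the divisors of $I$. So $(a)$ is Farkas' lemma. For $(b)$, take a vertex of the polyhedron $\{\gamma\in\ma C\,|\,\gamma(E_R)=\gamma_0(E_R)\text{ for }R\in I\}$. The smallest face of $\ma C$ containing it is separated by the divisors of $I$, hence it contains no other generator.
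\end{proof}

\section{Derivatives of the volume polynomial}\label{volume}
\noindent Let $f(x):=x^m$, a polynomial on $\Nu(B)$. We write $\de_L$ for the derivative along $L\in\Nu(B)$, and say that a polynomial $p$ is \emph{invariant} along $L$ if $\de_Lp=0$. For a set $I$ of linear forms, $\ord_Ip$ is the largest $a$ such that $p$ lies in the $a$th power of the ideal generated by $I$. It does not decrease under derivatives along classes on which $I$ vanishes. We will constantly use the following remark:
\begin{equation}\label{basic}
\text{a non-zero multiple of a linear form $t$ is invariant along $L$ only if $t(L)=0$.}
\end{equation}

For a prime divisor $E$ we have $\de_Ef=m\,E\cdot x^{m-1}$. Hence, for every face $H$, $\ord_H\de_Ef$ is the dimension of the general fiber of $E$ over its image in $B_H$. In particular $t_R^{d_R}$ divides $\de_{E_R}f$.

\begin{lemma}\label{monomial}
Let $t_0,\dotsc,t_j$ be independent linear forms, $a_0,\dotsc,a_j$ positive integers, and $p$ a polynomial. Suppose that for each $i$ the power $t_i^{a_i}$ divides either $p$, or $\de_{L_i}p$ for some vector $L_i$ on which $t_0,\dotsc,t_{i-1}$ do not all vanish. Then $\ord_{\{t_0,\dotsc,t_j\}}p\geq\sum a_i$.
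\end{lemma}
\begin{proof}
Complete the $t_i$ to coordinates, and regard $p\neq0$ as a polynomial in the $t_i$. Among its monomials of lowest degree, let $t^b=\prod t_i^{b_i}$ be the lexicographically smallest. We show that $b_i\geq a_i$ by induction on $i$; this is clear if $t_i^{a_i}$ divides $p$. Otherwise let $l<i$ be the first index with $t_l(L_i)\neq0$, so that $b_l\geq1$. By the choice of $t^b$, no other monomial of $p$ contributes to the coefficient of $t^b/t_l$ in $\de_{L_i}p$. This coefficient is therefore non-zero, and $b_i\geq a_i$.
\end{proof}

\begin{corollary}\label{count}
Let $F$ be a face, and $I$ a set of divisorial rays rooted at $R_0\not\subset F$, with $E_R\perp F$ for $R\neq R_0$. Assume that $E_0$ is marked, or that it is not positive on any thin ray of $I$. Then there is a subset $I'\subset I$, which is a basis of the span of $I$ modulo $F$, such that
$$\ord_{I'}\de_{E_0}f\geq\#I'+\sum\{v_\Delta\,|\,\Delta\neq E_0,\ \Delta\perp F,\ \Delta\not\perp I\}.$$
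\end{corollary}
\begin{proof}
We choose $I'=\{R_0,\dotsc,R_j\}$ successively, so that each new ray has an arrow to an earlier one. This is possible because a path to $R_0$, starting outside the span already obtained, has to enter that span.

Set $p:=\de_{E_0}f$. If $E_i=E_0$, then $t_i^{d_i}$ divides $p$. Otherwise $\de_{E_i}p$ is divisible by $t_i^{d_i}$ if $t_i(E_0)=0$, and by $t_i^{d_i-1}$ if $t_i(E_0)>0$. By Lemma \ref{sweep} and the assumption on $E_0$, the exponent is always at least $1+\sum\{v_\Delta\,|\,\Delta\neq E_0,\ t_i(\Delta)>0\}$.

Given $\Delta$ as in the statement, take the first $i$ with $t_i(\Delta)\neq0$. Then $\Delta\neq E_i$ by our choice of $I'$, so $t_i(\Delta)>0$. Now we apply Lemma \ref{monomial}.
\end{proof}

\begin{lemma}\label{horizontal}
Let $B\to W$ be a special contraction of relative dimension $e$, and $F$ a face. Let $I$ be a strongly connected set of contracted rays, whose divisors are horizontal and vanish on $F$. Assume that no non-zero contracted movable class vanishes on $V_I$. If some prime divisor of $W$ has reducible pull-back to $B$, then
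$$\dim(\text{span of $I$ modulo $F$})+\sum\{v_\Delta\,|\,\Delta\perp F,\ \Delta\not\perp I\}\leq e.$$
\end{lemma}
\begin{proof}
Consider the contracted rays whose divisor is a component of this pull-back. By Zariski's lemma and Lemma \ref{convex}$(a)$, they generate a cone containing a non-zero movable class. So one of them, say $R_0$, does not vanish on $V_I$, and $I\cup\{R_0\}$ is rooted at $R_0$. The divisor $E_0$ vanishes on $I$, and has relative dimension $e$ over its image. We conclude by Corollary \ref{count}.
\end{proof}

\section{Choosing the base}\label{base}
\noindent This section and the next two are devoted to the following result.

\begin{thm}\label{key}
Let $X$ be a smooth Fano variety over $\Bbbk$, of positive dimension, with no small elementary contraction and with $\delta_X\leq3$. Then there is a special contraction $X\to B$, with $\dim B>0$, such that one of the following holds:
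\begin{enumerate}[$(i)$]
\item $\kappa(B)\leq2\dim B$;
\item $\dim B=4$ and $\kappa(B)=\rho_B=9$. All the rays of $B$ are divisorial, the divisors of two commuting rays always meet, and the assumptions and conclusions of Proposition \ref{lattice} hold with $F=0$.
\end{enumerate}
\end{thm}

\emph{From now on we assume that no special contraction satisfies $(i)$.}

Starting from $X$, let us contract rays of fiber type as long as possible. No marked divisors appear, so we never reach a base with Picard number $1$, which would satisfy $(i)$. Hence there is a special contraction $X\to B$, with $m=\dim B>0$, such that all the rays of $B$ are divisorial. We fix one with $m$ minimal, and set $\kappa:=\kappa(B)\geq2m+1$.

\begin{lemma}\label{tower}
\begin{enumerate}[$(a)$]
\item If $H$ is a face of fiber type, then $\kappa-|H|\leq\dim B_H$.
\item If $G$ is birational and $\kappa-|G|>m$, then every face adjacent to $G$ is birational.
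\item Let $F$ be birational with $\kappa-|F|>m$. Let $H\supset F$ be a face of fiber type, such that $H/F$ is generated by a strongly connected set of rays with unmarked divisors vanishing on $F$. If these divisors separate $H/F$, then $H=\NE(B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $G^+$ be adjacent to a face $G$, with $\dim B_{G^+}<\dim B_G$, and let $R$ be a ray of $G^+$ not in $G$. Since $G^+\smallsetminus G$ contains a movable class, a marked divisor vanishing on $G$ is non-negative on $R$. Hence
\begin{equation}\label{step}
|G^+|-|G|\leq1+v(R)\leq d_R.
\end{equation}
If $B\to B_G$ and $B\to B_{G^+}$ are both special, then the images of $E_R$ have codimension at most one, so that $d_R\leq\dim B_G-\dim B_{G^+}$.

Let $B_{H'}$ be the special model of $B_H$, with $H'\subset H$. By the minimality of $m$, a sequence of elementary contractions of fiber type leads from $B_{H'}$ to a point. Summing \eqref{step} we get $\kappa-|H|\leq\kappa-|H'|\leq\dim B_H$, which is $(a)$.

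If moreover $H$ is adjacent to a birational face $G$, take $R$ in $H'$ and not in $G$. Then $d_R\leq m-\dim B_H$, and \eqref{step} gives $\kappa-|G|\leq m$. This is $(b)$.

In $(c)$, some of the given divisors is positive on a movable class of $H$, so it is horizontal. By strong connectedness they are all horizontal, and their rays lie in $H'$. By $(a)$ we have $|H|-|F|>m-\dim B_H$. So by Lemma \ref{horizontal} every prime divisor of $B_{H'}$ has irreducible pull-back to $B$. Then $\kappa(B_{H'})=\kappa-|H'|\leq\dim B_{H'}$, and $B_{H'}$ must be a point.
\end{proof}

\begin{lemma}\label{point}
If the contraction of a birational face $G$ maps a prime divisor $E$ to a point, then $\kappa-|G|\leq3$. Moreover $m\geq4$.
\end{lemma}
\begin{proof}
A marked divisor $\Delta\perp G$ is a pull-back from $B_G$, so it is disjoint from $E$. The classes from $B_G$ and the components of these $\ph^*\Delta$ span a subspace of $\Nu(X)$ of dimension $\kappa-|G|$. This subspace is trivial on any prime divisor over $E$, and $\delta_X\leq3$.

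Clearly $m\neq1$. Every marked divisor is positive on some ray $R$, and $v(R)\leq d_R-1$. If $m=2$, there are no marked divisors, and the first statement gives $\kappa\leq4$. Let $m=3$. If some ray has $d_R=2$, then $|R|\leq3$ and $\kappa\leq6$. Otherwise there are no marked divisors, and the curves in an exceptional divisor span a plane in $\N(B)$, so that $\kappa=\rho_B\leq5$. In each case $\kappa\leq2m$, against our assumption.
\end{proof}

We fix a sink $K_0$ of the set of all the rays of $B$.

\begin{lemma}\label{unmarked}
The divisors of $K_0$ are unmarked.
\end{lemma}
\begin{proof}
Lemma \ref{convex}$(b)$ gives a face $\Phi$, generated by rays of $K_0$, with a movable class positive on all the divisors of $K_0$. Let $e:=m-\dim B_\Phi$, and suppose that $E_0$ is marked for some $R_0\in K_0$. It is positive on a ray $R$ of $\Phi$, and $E_R$ is horizontal, so $v_{E_0}\leq d_R\leq e$. Corollary \ref{count} gives $|\Phi|-v_{E_0}\leq m-1$. Then $\kappa\leq|\Phi|+m-e\leq2m-1$ by Lemma \ref{tower}$(a)$, a contradiction.
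\end{proof}

\begin{proposition}\label{process}
There exist birational faces $F\subset G$, sets of rays $\ma R_F\supset\ma R_G$ with respective sinks $K$ and $K_1$, where $K_1\subset K\subset K_0$, and a polynomial $h=\de_{E^1}\cdots\de_{E^\ell}f$ with $0\leq\ell\leq\dim F$, such that:
\begin{enumerate}[$(a)$]
\item $\ma R_F$ contains the rays adjacent to $F$, and its divisors vanish on $F$; the same holds for $G$;
\item $\ord_Fh\geq|F|$, and $F=0$ if $\ell=0$;
\item for $R\in K$, the polynomial $u_R:=\de_{E_R}h$ is a non-zero multiple of $t_R^{d_R}$;
\item for some $R_0\in K$, the polynomial $u_{R_0}$ is invariant along $V_{K_1}$;
\item $\kappa-|G|\geq m+3$.
\end{enumerate}
\end{proposition}
\begin{proof}
Given a birational face $F$ and prime divisors $E^1,\dotsc,E^\ell$, let $h:=\de_{E^1}\cdots\de_{E^\ell}f$ and
$$\ma R_F:=\{R\,|\,E_R\perp F\text{ and }t_R(E^i)=0\text{ for every }i\}.$$
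We call these data a \emph{stage} if $h\neq0$, $\ord_Fh\geq|F|$, and:
\begin{itemize}
\item the divisor of every ray adjacent to $F$ vanishes on $F$;
\item if $E_R\perp F$ and some birational face contains $F$ and $R$, then $R\in\ma R_F$.
\end{itemize}
At a stage we have $|F|\leq m-\ell$, so $(a)$ holds for $F$ by Lemma \ref{tower}$(b)$. For $R\in\ma R_F$, the polynomial $u_R=\de_{E_R}h$ is divisible by $t_R^{d_R}$. If $R\to R'$ and $u_{R'}\neq0$, then $\de_{E_{R'}}u_R=\de_{E_R}u_{R'}\neq0$ by \eqref{basic}. So on a sink of $\ma R_F$ the $u_R$ are either all zero or all non-zero.

We start with $F=0$, $\ell=0$ and $K=K_0$. Suppose that we have a stage, and a sink $K\subset K_0$ of $\ma R_F$ satisfying $(c)$.

\smallskip

\emph{The next stage.} Consider the birational faces $G\supsetneq F$ such that $G/F$ is linearly spanned by a subset of $\ma R_F$ rooted at a ray of $K$. They exist, because a divisor of $K$ is negative on some ray adjacent to $F$. We choose any maximal one, with root $R_0$. The set of all the rays of $\ma R_F$ in $G$ is again rooted at $R_0$.

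A thin ray of this set which is positive on $E_0$ is also a root, and belongs to $K$. Since $G$ contains no thin cycle, we can assume that there is no such ray. Set $E^{\ell+1}:=E_0$. Then $u_{R_0}$ has order at least $|F|$ along $F$. By Corollary \ref{count} it has order at least $|G|-|F|$ along a basis of $G/F$. Hence $\ord_Gu_{R_0}\geq|G|$.

Every face adjacent to $G$ is birational by Lemma \ref{tower}$(b)$, and contains a ray $R\in\ma R_F$ not in $G$. By maximality $E_R\perp G$, and then $E_R$ is the divisor of every ray of this face not in $G$.

Now let $R$ be a ray with $E_R\perp G$, lying in a birational face $H\supset G$. Then $R\in\ma R_F$; suppose that $t_R(E_0)\neq0$. Among the rays of $\ma R_F$ in $H$, let $I$ be those with a path to $R$, and $J$ the others. By Lemma \ref{convex}$(a)$ some effective combination of the divisors of $J$ is negative on $J$, and it vanishes on $F$ and $I$. So $F$ and $I$ generate a birational face strictly containing $G$, with $I$ rooted at $R\in K$. This contradicts maximality. We conclude that $G$ and $E^1,\dotsc,E^{\ell+1}$ form a stage.

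\smallskip

\emph{The next sink.} We claim that $K\cap\ma R_G\neq\emptyset$. Otherwise $V_K$ vanishes on the rays adjacent to $G$, so that $\dim V_K\leq\dim G-\dim F$. Let $\Delta_1,\dotsc,\Delta_b$ be the marked divisors which vanish on $G$ and not on $K$; they are non-negative on $K$ by Lemma \ref{unmarked}.

We differentiate $h$ successively $v_{\Delta_i}$ times along each $\Delta_i$. For $R\in K$, the polynomial $u_R$ stays divisible by $t_R$, because $d_R>v(R)$. It also stays non-zero: at each step this holds by \eqref{basic} for a ray positive on $\Delta_i$, hence for all of $K$. The order of $u_{R_0}$ along $G$ does not decrease, so $|G|+\sum v_{\Delta_i}\leq m-1$.

Lemma \ref{convex}$(b)$, applied to $K$ in $\NE(B)/F$, gives a face of fiber type $\Phi\supset F$ with $|\Phi|\leq|G|+\sum v_{\Delta_i}\leq m-1$. This contradicts Lemma \ref{tower}$(a)$ and proves the claim.

Thus $K\cap\ma R_G$ contains a sink $K_1$ of $\ma R_G$. If $K_1$ satisfies $(c)$ at the new stage, we iterate. The degree drops each time, so we eventually obtain $(d)$.

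Finally $|G|\leq m-\ell-1$. If $|G|=m-1$, then $\ell=0$ and $E_0$ is contracted to a point, which is excluded by Lemma \ref{point}. So $|G|\leq m-2$, and we get $(e)$.
\end{proof}

\section{Showing that the intersection numbers come from a quadratic form}\label{form}
\noindent We keep the notation of Proposition \ref{process}, and prove the following.

\begin{proposition}\label{rigid}
There is a polynomial $\mu\neq0$, invariant along $V_K$, such that $u_R\in\R\,t_R\mu$ for every $R\in K$.
\end{proposition}

For $R\in K$ set $\Lambda_R:=\{L\,|\,\de_Lu_R=0\}$; note that $t_R$ vanishes on $\Lambda_R$. The relation $E_R\in\Lambda_{R'}$ is symmetric, and implies that $R$ and $R'$ commute. Moreover:
\begin{equation}\label{transport}
\text{if }R\to R',\text{ then }\Lambda_R\cap t_{R'}^\perp\subset\Lambda_{R'}.
\end{equation}
Indeed, for $L$ in this intersection, $\de_Lu_{R'}$ is divisible by $t_{R'}$ and invariant along $E_R$.

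Let $I\subset K$. We call $R'\in K$ an \emph{exit ray} for $I$ if $t'$ is non-zero on $V_I$, and there is an arrow $R\to R'$ with $R\in K$ and $V_I\subset\Lambda_R$. By \eqref{transport}, every path from a ray $R$ with $V_I\subset\Lambda_R$ to a ray of $I$ contains an exit ray. In particular every non-empty subset of $K_1$ has an exit ray. A \emph{partner} of $R'$ is a ray $R_1\in K$ such that $E_1$ is a divisor of $I$, $t'(E_1)>0$, and $t_1$ is positive on some divisor of $I$.

\begin{lemma}\label{exit}
Let $R'$ be an exit ray for $I$, and set $W:=V_I$.
\begin{enumerate}[$(a)$]
\item We have $d'=1$ and $W\cap t'^\perp\subset\Lambda'$, and $t'$ is non-negative on the divisors of $I$.
\item If $R_1$ is a partner, then $t'$ and $t_1$ are independent on $W$, and $W\cap t'^\perp\cap t_1^\perp\subset\Lambda_1$. Moreover $d_1=1$ and $t_1(E')>0$, so that $R',R_1$ is a thin cycle.
\item Let $R_1,R_2$ be partners with $t_2(E_1)=0$, and $t_2$ non-zero on $W\cap t'^\perp\cap t_1^\perp$. Then $u'=t'\mu$ with $\mu$ invariant along $W$. For every partner $R$ we have $\de_{E'}u_R=t'(E_R)\mu$ and $W\cap t_R^\perp\subset\Lambda_R$.
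\end{enumerate}
\end{lemma}
\begin{proof}
Let $R\to R'$ be as in the definition. The polynomial $\de_{E_R}u'=\de_{E'}u_R$ is non-zero, so $E'\notin W$. It is invariant along $W$, hence not divisible by $t'$, so $d'=1$. With \eqref{transport} this gives $(a)$.

The form $t_1$ takes both signs on the divisors of $I$, so it is not proportional to $t'$ on $W$. The polynomial $\de_{E'}u_1=\de_{E_1}u'$ is non-zero and invariant along $W\cap t'^\perp$, hence not divisible by $t_1$. Thus $d_1=1$ and $t_1(E')>0$, and \eqref{transport} completes $(b)$.

In $(c)$, the polynomial $\de_{E_1}u_2=\de_{E_2}u_1$ is divisible by $t_2$ and invariant along $W\cap t'^\perp\cap t_1^\perp$, so it is zero. Then $\mu:=\de_{E_1}u'/t'(E_1)$ is invariant along $E_2$ and $W\cap t'^\perp$, hence along $W$. We get $u'=t'\mu$ by applying \eqref{basic} to the difference. Finally, for $L\in W\cap t_R^\perp$, the polynomial $\de_Lu_R$ is divisible by $t_R$ and invariant along $E'$, so it is zero.
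\end{proof}

\begin{lemma}\label{spread}
Let $\mu\neq0$ be a polynomial, and $K^\flat$ the set of the $R\in K$ with $u_R\in\R\,t_R\mu$ and $\de_{E_R}\mu=0$.
\begin{enumerate}[$(a)$]
\item If $R\in K^\flat$, $R\to R'\in K$ and $\de_{E'}\mu=0$, then $R'\in K^\flat$.
\item If the matrix $(t_R(E_{R'}))_{R,R'\in K^\flat}$ has rank at least $3$, then $K^\flat=K$.
\end{enumerate}
\end{lemma}
\begin{proof}
In $(a)$ we have $\de_{E_R}u'=\de_{E'}u_R\in\R\mu$. So $u'-ct'\mu$ is invariant along $E_R$ for some constant $c$, and it vanishes by \eqref{basic}.

For $L\in V_{K^\flat}$ we have $\de_L^2h=q(L)\mu$, where $q$ is a quadratic form, of rank at least $3$ in case $(b)$. Given $R\in K^\flat$ and $R\to R'\in K$, choose $L\in V_{K^\flat}$ with $t'(L)=0$ and $q(L)\neq0$. Then $q(L)\de_{E'}\mu=\de_L^2u'$ is divisible by $t'$ and invariant along $E_R$, so it is zero. We conclude by $(a)$, since $K$ is strongly connected.
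\end{proof}

\begin{lemma}\label{blocks}
Let $G'$ be a birational face whose adjacent faces are birational, and let $H$ be minimal among the faces of fiber type containing $G'$. Let $I$ be a set of rays adjacent to $G'$, with divisors vanishing on $G'$, which generates $H/G'$. Call a ray of $I$ horizontal or vertical if its divisor is so for $H$. Let $H_0\subset H/G'$ be the subcone where the divisors of the vertical rays vanish.
\begin{enumerate}[$(a)$]
\item The vertical rays split into strongly connected \emph{blocks}. The divisors of a block vanish on the other rays of $I$, map onto a divisor in $B_H$, and have a combination with positive coefficients which vanishes on $H$.
\item If there are no horizontal rays, then $\dim H_0=1$. Otherwise the horizontal rays are strongly connected and generate $H_0$, and their divisors separate $H_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By minimality, the non-zero movable classes of $H$ map to the interior of $H/G'$. So an effective divisor which vanishes on $G'$, and is non-positive on $H$, vanishes on $H$.

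Vertical divisors vanish on horizontal rays. Pull back an ample divisor of $B_H$ containing the images of the divisors of the vertical rays, and let $D$ be the part of the pull-back supported on these divisors. Then $D$ is non-positive on $H$, so $D\perp H$. If $S$ is a sink of the set of vertical rays, the part $D_S$ of $D$ supported on the divisors of $S$ is also non-positive on $H$, so $D_S\perp H$. Therefore no other vertical ray has an arrow to $S$, and the vertical rays are a union of sinks. The divisors of $S$ have the same image by strong connectedness, and this image is a divisor because $D_S$ is a pull-back. This is $(a)$.

A class in $H_0$ is the sum of a non-negative combination of horizontal rays, and of a non-negative combination of vertical rays which lies in $H_0$. The latter is movable, hence zero or interior to $H/G'$. If there are no horizontal rays, this forces $\dim H_0=1$. Otherwise $\dim H_0\geq2$, and the extremal rays of $H_0$ are horizontal.

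In this case we apply Lemma \ref{convex}$(b)$ to $H_0$ and to a sink of the horizontal rays, taking for $\gamma_0$ a general curve in a general fiber. The resulting face contains a non-zero movable class, so it is $H_0$. This gives $(b)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rigid}]
By Lemma \ref{convex}$(b)$, applied to $K_1$ in $\NE(B)/G$, there is a face $H\supset G$ of fiber type such that the set $I$ of its rays adjacent to $G$ is contained in $K_1$. We take $H$ minimal, and use Lemma \ref{blocks} with $G'=G$. Set $e:=m-\dim B_H$. By Lemma \ref{tower}$(a)$ and Proposition \ref{process}$(e)$,
\begin{equation}\label{large}
|H|-|G|\geq e+3.
\end{equation}

\medskip

\noindent\textbf{Case 1: there are no vertical rays.} By Lemmas \ref{blocks}$(b)$ and \ref{tower}$(c)$ we have $H=\NE(B)$. So every proper face containing $G$ is birational, and $V_I$ equals $W_1:=G^\perp$. Let $R'$ be an exit ray for $I$. It has a partner $R_1\in I$, because $I$ is strongly connected.

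We have $\dim W_1\geq4$. Otherwise $t'$, $t_1$ and at most one more ray $R$ span the dual of $W_1$. Since $v(R')=v(R_1)=0$ and $v(R)\leq m-2$, we would get $\kappa-|G|\leq m+1$.

We show that $E_R\in\Lambda_1$ for every $R\in I$ adjacent to the face spanned by $G$ and $R_1$. The forms $t',t_1,t_R$ are independent on $W_1$, for otherwise the birational face spanned by $G,R_1,R$ would contain the thin cycle $R',R_1$. Suppose that $p:=\de_{E_R}u_1=\de_{E_1}u_R$ is non-zero. It is invariant along $W_1\cap t'^\perp\cap t_1^\perp$, so it is not divisible by $t_R$; neither is $u_1$. Hence $d_R=1$ and $t_R(E_1)>0$, and then $t_1(E_R)=0$ as there is no thin cycle. Since $p\neq0$, we get $t'(E_R)>0$, so $R$ is a partner. Now $p$ is divisible by $t_1$ and invariant along $W_1\cap t'^\perp\cap t_R^\perp$, against \eqref{basic}.

Let $I_2$ be the set of these rays $R$. Their divisors vanish on $R_1$. By Lemma \ref{blocks}$(b)$, $I_2$ is strongly connected and $V_{I_2}$ equals $W_2:=W_1\cap t_1^\perp$; thus $W_2\subset\Lambda_1$.

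Choose $R''\in I$ with $t''(E_1)>0$. It is an exit ray for $I_2$, and has a partner $R_2\in I_2$. As $\dim W_2\geq3$, the same argument gives $W_2\cap t_2^\perp\subset\Lambda_2$. The non-zero polynomial $\mu:=\de_{E_2}u''=\de_{E''}u_2$ is then invariant along $W_2\cap t''^\perp$, $W_2\cap t_2^\perp$ and $E_1$, which span $W_1$. Hence $u''\in\R\,t''\mu$. Lemma \ref{spread} gives first $I\subset K^\flat$, and then $K^\flat=K$.

\medskip

\noindent\textbf{Case 2: there are blocks $S_1,\dotsc,S_a$, with $a\geq1$.} Set $W_j:=V_{S_j}$, and let $D_j\in W_j$ be the combination given by Lemma \ref{blocks}$(a)$. Every ray of $S_j$ is positive on some divisor of $S_j$, because it vanishes on $D_j$.

\smallskip

\emph{Step 1. Each block has exactly two divisors, and a ray with $d=1$.}

Let $R'$ be an exit ray for $S_1$, and $R_1\in S_1$ a partner. Set $M:=W_1\cap t'^\perp\cap t_1^\perp$. Since $t'(D_1)>0$, the space $W_1\cap t_1^\perp$ is spanned by $M$ and $D_1$.

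Let $R\in S_1$ with $t_1(E_R)\neq0$; we claim that $t_R$ is proportional to $t_1$ on $W_1$. This is clear if $t_R$ vanishes on $M$. Otherwise $t_R$ divides neither $u_1$ nor $\de_{E_R}u_1=\de_{E_1}u_R\neq0$, so $R_1,R$ is a thin cycle. Then $t_1+t_R$ is a movable class in $H$, and it vanishes on $W_1$.

Choose a divisor $\wi E_1$ of $S_1$ with $t_1(\wi E_1)>0$. By the claim, $\wi E_1+t_1(\wi E_1)E_1$ vanishes on the rays of $S_1$ with divisor $E_1$ or $\wi E_1$, so it is non-negative on $H$. Being vertical, it vanishes on an interior class, hence on $H$. As $S_1$ is strongly connected, it has no other divisor.

\smallskip

\emph{Step 2. We have $a\geq3$.}

By Step 1, $\dim H/G\leq\dim H_0+a$. Let $\wi R_1\in S_1$ be a ray with divisor $\wi E_1$. A positive combination $\gamma_1$ of $R_1$ and $\wi R_1$ vanishes on $W_1$, so it is movable and lies in $H_0$. A marked divisor which vanishes on $G$ and not on $H$ is non-negative on $H$, hence positive on $\gamma_1$.

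If there are no horizontal rays, then $|H|-|G|\leq1+a+v(\wi R_1)\leq a+d_{\wi R_1}\leq a+e$. Otherwise some horizontal ray has a divisor which is non-zero on $\gamma_1$. So the horizontal rays, together with one of $R_1$ and $\wi R_1$, form a set rooted at the latter. Its span modulo $G$ contains $H_0$ properly, and Corollary \ref{count} gives $|H|-|G|\leq e+a-1$. In both cases we conclude by \eqref{large}.

\smallskip

\emph{Step 3. If $i\neq j$, then $W_j\subset\Lambda_R$ for every $R\in S_i$.}

The statement is symmetric in $i$ and $j$. Take an exit ray $R'$ for $S_i\cup S_j$, with a partner $R$, say in $S_i$. Then $W_j\subset\Lambda_R$: this is Lemma \ref{exit}$(b)$ if $t'$ vanishes on $W_j$, and Lemma \ref{exit}$(c)$ otherwise. It extends to all of $S_i$ by \eqref{transport}.

\smallskip

\emph{Step 4. If $R\in K_1$, $W_2\subset\Lambda_R$ and $E_R$ is not a divisor of $S_1$, then $E_R$ vanishes on $S_1$.}

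The divisor $E_R$ vanishes on $S_2$, hence on an interior class of $H/G$. If it is not a divisor of $I$, then it is non-negative on $H$, so it vanishes on $H$. If it belongs to a block, we use Lemma \ref{blocks}$(a)$.

It remains to exclude that $E_R$ is the divisor of a horizontal ray. As in Step 2, some horizontal ray has an arrow to a ray $R_2\in S_2$. For every horizontal ray $Q$, the polynomial $\de_{E_Q}u_2$ is divisible by $t_Q$. It is non-zero for one $Q$, hence for all by strong connectedness, whereas $\de_{E_R}u_2=0$.

\smallskip

\emph{Step 5. Conclusion.}

By Step 3, a path in $K_1$ from $S_3$ to $S_1$ contains an exit ray $R'\in K_1$ for $S_1\cup S_2$. It has a partner in one block, hence in both by Lemma \ref{exit} and Step 4. We rename the rays so that $R_j\in S_j$ are partners, and $\wi E_j$ is the other divisor of $S_j$, for $j=1,2$. By Lemma \ref{exit}$(c)$ we have $u'=t'\mu$ with $\mu$ invariant along $W_1+W_2$, and $\mu$ is proportional to $\de_{E'}u_1$ and to $\de_{E'}u_2$.

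By the same lemma and \eqref{transport}, $D_j\in\Lambda_R$ for every ray $R\in K$ with divisor $E_j$ or $\wi E_j$. In particular each of these rays is positive on one of the two divisors.

Let $R''\in\ma R_G$ be a ray with $t''(D_1)>0$. Then $R''\in K_1$, and $E''$ is not a divisor of $S_1$. We claim that $t''$ is non-zero on $W_2$. Otherwise $W_2\subset\Lambda''$ by \eqref{transport}. Thus $\de_{E''}\mu=0$, and $E''$ vanishes on $S_1$ by Step 4. Then $\de_{E''}u_1$ is divisible by $t_1$ and invariant along $E'$, so it is zero. By \eqref{transport} we get $W_1\subset\Lambda''$, against $t''(D_1)>0$. Therefore $R''$ is an exit ray both for $S_1$ and for $S_2$.

We can choose such an $R''$ with
$$t''(E_1)=0\quad\text{and}\quad t''(E_2)>0.$$
Indeed, take first $R''$ adjacent to the face spanned by $G$ and $R_1$. By Lemma \ref{tower}$(b)$ it lies in a birational face with $R_1$, so $t''(E_1)=0$ by Lemma \ref{exit}$(b)$. If $t''(E_2)=0$, then $t''(\wi E_2)>0$. In this case all the rays of $\ma R_G$ with divisor $\wi E_2$ have $d=1$, as do those with divisor $E_1$.

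Add to a general ample class of $B_G$ the largest multiples of $E_1$ and of $\wi E_2$ which keep it nef. The resulting class supports a birational face $G'$, spanned by $G$ and by one ray for each of these two divisors, and $|G'|=|G|+2$. Now take $R''$ adjacent to $G'$. As before $t''(E_1)=t''(\wi E_2)=0$, so that $t''(E_2)>0$.

For this $R''$, the polynomial $\de_{E_2}u''=\de_{E''}u_2$ is invariant along $W_2\cap t''^\perp$ and $D_2$, hence along $W_2$. On the hyperplane $t_2=0$, both this polynomial and $\mu$ are non-zero constant multiples of $u_2/t_2$. Being invariant along $E_2$, they are proportional, and $u''\in\R\,t''\mu$ by \eqref{basic}. Moreover $E_1\in W_1\cap t''^\perp\subset\Lambda''$, so $\de_{E''}\mu=0$.

Thus $R''\in K^\flat$, and $S_1\cup S_2\subset K^\flat$ by Lemma \ref{spread}$(a)$. The forms $t_1,t_2,t''$ are independent on $E_1,E_2,D_2$, so $K^\flat=K$ by Lemma \ref{spread}$(b)$.
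\end{proof}

\section{Showing that $B$ is a $4$-fold with Picard number $9$}\label{rank}

\begin{proposition}\label{lattice}
Let $F$ be a birational face, $V:=F^\perp$, and assume that $r:=\dim V\geq m+4$. Suppose that $\NE(B)/F$ is generated by a strongly connected set $K$ of rays with $d_R=1$, whose divisors are unmarked and lie in $V$. Suppose also that $V$ has a non-degenerate symmetric bilinear form $q$ and a vector $A$ such that, for every $R\in K$,
$$q(E_R,\cdot)=c_Rt_R\ \text{ with }c_R>0,\qquad t_R(A)=1.$$
Call \emph{cusp} a proper face of fiber type containing $F$. Then:
\begin{enumerate}[$(a)$]
\item any set of at most $r-6$ commuting rays of $K$ lies in a cusp;
\item a cusp is a facet, and its rays in $K$ come in pairs $R,\wi R$, with $E_R+E_{\wi R}$ a multiple of the supporting class, which is isotropic;
\item $q$ has signature $(1,r-1)$, and the nef classes in $V$ lie in the closed positive cone;
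\item given at most $r-3$ commuting rays, the rays of $K$ commuting with them are strongly connected, and their divisors span the subspace of $V$ where the given rays vanish;
\item $r\leq9$.
\end{enumerate}
\end{proposition}
\begin{proof}
We work modulo $F$, with the rays of $K$, and write $q(L):=q(L,L)$. Two distinct rays either commute or form a thin cycle. In the second case $q(E_R+E_{R'})\geq0$, with equality if and only if $t_R(E_{R'})=t_{R'}(E_R)=1$. Commuting rays $R_i$ span a birational face, supported by $A+\sum E_i$, and $q$ is negative definite on the span of the $E_i$. All the birational faces are of this form.

\smallskip

$(a)$ If not, the quotient of the cone by the given rays is the cone over a simplicial polytope of dimension at least $5$, whose proper faces are the commuting sets. The dual polytope has a $2$-face with at most four sides \cite{kalai}, and here it cannot be a triangle. We obtain two thin cycles $R_1,\wi R_1$ and $R_2,\wi R_2$, commuting with each other and with the given rays.

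The classes $E_1+\wi E_1$ and $E_2+\wi E_2$ are orthogonal, with $q\geq0$. A facet gives a negative definite hyperplane in $V$, so these classes are proportional. Then $E_1+\wi E_1$ is nef and supports a cusp containing the given rays, a contradiction.

\smallskip

$(b)$ Let $H$ be a minimal cusp. By Lemmas \ref{blocks} and \ref{tower}$(c)$ it has a block, so some effective combination $N\neq0$ of its divisors vanishes on $H$; note that $N$ is nef. Looking at a facet of $H$, we see that $q$ is negative semidefinite on the span of the divisors of $H$, with radical $\R N$.

Every ray $R$ of $H$ fails to commute with some ray $\wi R$ of $H$: take a facet of $H$ containing $R$, and the neighboring facet opposite to $R$. Then $E_R+E_{\wi R}\in\R N$ and $c_R=c_{\wi R}$.

Let $H^+$ be a face adjacent to $H$ on which $N$ is non-zero. Its rays are strongly connected, and $q$ is non-degenerate on the span of their divisors. So $H^+=\NE(B)$ by Lemma \ref{tower}$(c)$. This gives $(b)$, and the signature of $q$.

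\smallskip

$(c)$ The supporting class of every facet has $q\geq0$, and pairs non-negatively with $N$.

\smallskip

$(d)$ By $(b)$, the rays adjacent to the given face are those commuting with it, so their divisors span the stated subspace. If they were disconnected, this subspace and its nef cone would split orthogonally, with one summand negative definite. This contradicts $(c)$.

\smallskip

$(e)$ Take a cusp, with supporting class $N$ normalized by $q(N,A)=2$. For each of its pairs we have $E_R+E_{\wi R}=c_RN$ and $q(N,\cdot)=t_R+t_{\wi R}$. In particular $q(N,\cdot)$ is integral on the divisors of $K$.

Let $R_1,\dotsc,R_a$ span a facet of the cusp, so that $a=r-2$. The class $\bar A:=A+\sum E_i$ lies in the plane $\Pi$ orthogonal to the $E_i$. We have $q(\bar A,N)=2$ and
$$q(\bar A)=q(A)+\sum c_i>\sum c_i.$$
Consider the second facet of the whole cone containing $R_1,\dotsc,R_a$.

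If it is a cusp, let $N'\in\Pi$ be its normalized class, and $b:=q(N,N')>0$. Then $\bar A=2(N+N')/b$ and $q(\bar A)=8/b$. Each $bc_i=q(N',E_i+\wi E_i)$ is a positive integer, so $a\leq b\sum c_i<8$.

If it is birational, it has one more ray $R_0$, with $E_0\in\Pi$, and $b:=q(N,E_0)$ is a positive integer. From $q(E_0)=-c_0$ and $q(\bar A,E_0)=c_0$ we get
$$\bar A=\frac{c_0(b+2)}{b^2}N+\frac2bE_0,\qquad q(\bar A)=\frac{4c_0(b+1)}{b^2}.$$
Each $bc_i/c_0=t_0(E_i+\wi E_i)$ is a positive integer, so $a<4(b+1)/b\leq8$.

In both cases $a\leq7$ and $r\leq9$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
We use the notation of Proposition \ref{process}. By Proposition \ref{rigid} there is a linear map $\lambda\colon V_K\to\N(B)$ such that $\de_Lh=\lambda(L)\mu$, and $\lambda(E_R)=c_Rt_R$ with $c_R\neq0$ for $R\in K$. By \eqref{basic}, $t_R$ does not divide $\mu$, so $d_R=1$.

The form $q(L,L'):=\lambda(L)(L')$ is symmetric. Since $K$ is strongly connected, the $c_R$ have the same sign, and we take them positive. A class in the radical of $q$ vanishes on $K$, on the rest of $\ma R_F$ and on $F$, so it is zero. Hence $V_K$ pairs perfectly with the span $\lambda(V_K)$ of $K$. By Lemma \ref{thin}$(c)$ there is $A\in V_K$ with $t_R(A)=1$ for every $R\in K$.

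The other rays of $\ma R_F$ vanish on $V_K$, so $K$ generates a face of $\NE(B)/F$. This face contains a thin cycle, and it is the whole cone by Lemma \ref{tower}$(c)$. Thus $K=\ma R_F$ and $V_K=F^\perp$. No marked divisor vanishes on $F$, because $v(R)=0$ for $R\in K$. Looking at the degree of $u_R$ we get $m-\ell-1\geq|F|+1$, so that
$$r:=\dim F^\perp=\kappa-|F|\geq m+\ell+3.$$
If $\ell=0$, then $\mu$ is constant and $m=2$, against Lemma \ref{point}. So $\ell\geq1$, and Proposition \ref{lattice} gives $m+\ell\leq6$. Since also $m\geq|F|+\ell+2\geq2\ell+2$, we have $\ell=1$ and $m\in\{4,5\}$.

\smallskip

Suppose that $m=5$, so that $r=9$. Let $p\neq0$ be the restriction of $f$ to $F^\perp$; then $t_R$ divides $\de_{E_R}p$ for every $R\in K$. If $t_R^2$ always did, Lemma \ref{monomial}, applied to a non-zero $\de_{E_R}p$, would give $9\leq4$. So for some $R$ the restriction of $(\de_{E_R}p)/t_R$ to $t_R=0$ is a non-zero cubic. It has the same divisibility property for the rays commuting with $R$.

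By Proposition \ref{lattice}$(d)$ we can repeat the argument, and we obtain a non-zero linear form with this property. Its derivatives along a spanning set of divisors are constants divisible by linear forms, hence zero. This is absurd.

\smallskip

Therefore $m=4$, $|F|=1$, there are no marked divisors, and $\kappa=\rho_B=r+1\geq9$. The face $F$ is the first one chosen in the proof of Proposition \ref{process}, and the above holds for every such choice. So every $R\in K_0$ can be taken as $F$. The rays adjacent to it then lie in $K_0$, commute with it, and have $d=1$. Their divisors meet $E_R$, by Proposition \ref{process}$(c)$. It follows that $K_0$ consists of all the rays of $B$, and that each hyperplane $t_R^\perp$ carries a form $q_R$ as in Proposition \ref{lattice}.

We glue these forms. Let $R_1,R_2$ be adjacent. By Proposition \ref{lattice}$(d)$, the forms $q_1$ and $q_2$ are proportional on $t_1^\perp\cap t_2^\perp$, because the ratios of the constants $c_R$ are determined by the numbers $t_R(E_{R'})$. So there is a form $q_{12}$ on $\Nu(B)$, unique up to a positive factor, which restricts to positive multiples of $q_1$ and $q_2$ and has $q_{12}(E_1,E_2)=0$.

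A $3$-dimensional face is spanned by commuting rays $R_1,R_2,R_3$. On $t_3^\perp\cap t_1^\perp$ and on $t_3^\perp\cap t_2^\perp$ the form $q_{12}$ is one and the same multiple of $q_3$, and $q_3(E_1,E_2)=0$. Hence $q_{12}$ is a multiple of $q_3$ on $t_3^\perp$, and it is proportional to $q_{13}$. The $2$-dimensional faces are connected through the $3$-dimensional ones, so all these forms are proportional.

Thus Proposition \ref{lattice} applies with $F=0$ and $A=-K_B$. It gives $\rho_B=9$, and we are in case $(ii)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{final}
\noindent In the next two statements $X$ is a smooth complex Fano $n$-fold with no small elementary contraction, such that $\delta_X\leq3$ and $\rho_X>2n$.

\begin{lemma}\label{fiber}
There is a special contraction $\pi\colon X\to Y$ whose generic fiber $\Sigma$ is a $4$-fold satisfying Theorem \ref{key}$(ii)$ with $B=\Sigma$.
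\end{lemma}
\begin{proof}
By Lemma \ref{delta} we can apply Theorem \ref{key} to $X$, then to the generic fiber, and so on. By \eqref{kappa}, case $(ii)$ must occur for some generic fiber $X'$; let $\ph\colon X'\to B$ be the corresponding contraction.

Let $R$ be a ray of $X'$ not contracted by $\ph$, with locus $\Gamma$, and suppose that $\Gamma$ dominates $B$. Fix an ample class $P$ on $X'$. The polynomial $L\mapsto\Gamma\cdot(P+\ph^*L)^{\dim\Gamma}$ on $\Nu(B)$ has leading term a positive multiple of $L^4$, and is divisible by $t_R(P+\ph^*L)$. So the volume polynomial of $B$ has a linear factor. The rays of $B$ are strongly connected and their divisors span $\Nu(B)$, so Lemma \ref{monomial} gives $9\leq4$, which is absurd.

Hence $\Gamma$ is the pull-back of an exceptional divisor of $B$. We apply Lemma \ref{convex}$(b)$ to the set of the rays not contracted by $\ph$, with $\gamma_0$ general. We get a face of fiber type of $\NE(X')$ whose span maps isomorphically to $\N(B)$, and whose rays have horizontal divisors. The generic fiber $\Sigma$ of its contraction has $\rho_\Sigma=9$, and $\dim\Sigma\leq4$ because the fibers are finite over $B$.

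Since $\rho_\Sigma>2\dim\Sigma$, case $(ii)$ occurs for $\Sigma$ or for one of its generic fibers. By dimension it occurs for $\Sigma$, with base $\Sigma$. Finally we pass to the special model.
\end{proof}

\begin{proposition}\label{product}
We have $X\cong Z\times Y$, where $Z$ is a Fano $4$-fold with $\rho_Z=9$.
\end{proposition}
\begin{proof}
The closure of an exceptional divisor of $\Sigma$ is negative on some ray contracted by $\pi$. In this way the rays of $\Sigma$ form a set $K$ of rays of $X$. By Lemma \ref{horizontal}, every prime divisor of $Y$ has irreducible pull-back, since $9>4$. Thus $K$ generates the face of $\pi$, and the kernel of $\Nu(X)\to\Nu(\Sigma)$ is $\pi^*\Nu(Y)$.

\smallskip

\emph{Step 1. If $R_1,R_2,R_3\in K$ commute, then $E_1\cap E_2\cap E_3=\emptyset$.}

This intersection is a union of fibers of each of the three contractions. If we take a fiber of one of them inside it, and saturate by the other two, the dimension grows by at least $2$. In particular the intersection is empty on $\Sigma$.

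By Proposition \ref{lattice} the three rays lie in a cusp. Its contraction $g\colon X\to Y'$ is special, because the cusp is a minimal face of fiber type. Set $\Delta_i:=g(E_i)$, so that $g^{-1}(\Delta_i)=E_i\cup\wi E_i$. The image of $\Sigma$ has Picard number $1$, and there the $\Delta_i$ meet pairwise but have no common point. So this image is a surface, and $\dim Y'=n-2$.

Suppose that $\Delta_1\cap\Delta_2\cap\Delta_3$ has a component $\Gamma$. Then $\dim\Gamma\geq n-5$ and the fibers over $\Gamma$ have dimension at least $3$, while $\dim g^{-1}(\Gamma)\leq n-2$. So the general fiber $\Phi$ over $\Gamma$ has dimension $3$. Up to exchanging some $E_i$ with $\wi E_i$, the set $E_1\cap E_2\cap E_3$ has dimension $n-2$ at some point of $\Theta:=\Phi\cap E_1\cap E_2\cap E_3$.

Every fiber $C_i$ of $R_i$ through a point of $\Theta$ lies in $\Theta$ and is one-dimensional. By \cite[Theorem 4.1]{AW} the contraction is a smooth blow-up near $C_i$. So $E_i$ is smooth along $\Theta$, and
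$$\Omega^1_{X|C_i}\cong\ol(-2)\oplus\ol^{\oplus(n-2)}\oplus\ol(1),$$
the last summand being the conormal bundle of $E_i$.

Suppose that the conormal lines of $E_1,\dotsc,E_{i-1}$ are independent at every point of $\Theta$. Along $C_i$ they span a trivial subbundle. A section of this subbundle which lies in $\ol(1)$ at one point lies in it everywhere, so it has a zero and vanishes. By induction $E_1,E_2,E_3$ are transverse along $\Theta$, a contradiction.

\smallskip

\emph{Step 2. The restriction $V_K\to\Nu(\Sigma)$ is an isomorphism.}

For commuting $R_1,R_2\in K$, let $V_{12}\subset V_K$ be spanned by $E_1$, $E_2$ and the divisors of the rays of $K$ commuting with both. It surjects onto $\Nu(\Sigma)$ by Proposition \ref{lattice}$(d)$. A class in the kernel comes from $Y$ and does not involve $E_1$ and $E_2$. By Step 1 it is trivial on $E_1\cap E_2$, which dominates $Y$, so it is zero.

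If $R_1,R_2,R_3$ commute, then $V_{12}\cap V_{13}$ also surjects onto $\Nu(\Sigma)$, so $V_{12}=V_{13}$. Hence all these spaces coincide with $V_K$.

\smallskip

\emph{Step 3. The second projection.}

By Proposition \ref{lattice}$(c)$ and duality, the positive cone of $q$ is contained in the cone generated by the divisors of $K$. Let $P\in V_K$ be a rational class, ample on $\Sigma$. It is an effective combination of these divisors, so it is nef on $X$. Let $\psi\colon X\to Z$ be the associated contraction. Since $P$ is $\pi$-ample, the map $(\psi,\pi)\colon X\to Z\times Y$ is finite.

Let $N,N'\in V_K$ be the classes of two distinct cusps. They are nef on $X$, and $N^3\equiv N'^3\equiv0$ by Steps 1 and 2. So $N+N'$ has Iitaka dimension at most $4$. As $q(N+N')>0$, the class $N+N'-\varepsilon P$ is effective for small $\varepsilon>0$. Therefore $\dim Z=4$, and $(\psi,\pi)$ is surjective.

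In particular $\psi$ is equidimensional, hence special, and $\psi^*\Nu(Z)=V_K$. The general fiber of $\pi$ is finite over $Z$. So the rays of $K$ map to divisorial rays of $Z$ with $d=1$ and unmarked divisors. By Lemma \ref{thin}$(c)$ the ramification divisor of $(\psi,\pi)$ vanishes on $K$, so it is vertical for $\pi$. But the pull-backs of the prime divisors of $Y$ are reduced, by Lemma \ref{thin}$(a)$. Thus $(\psi,\pi)$ is \'etale over $Z_{\mathrm{reg}}\times Y_{\mathrm{reg}}$.

The preimage of this open subset has complement of codimension at least $2$ in $X$, so it is simply connected. It is then the product of the universal covers of $Z_{\mathrm{reg}}$ and $Y_{\mathrm{reg}}$. These covers are trivial, because $\psi$ and $\pi$ have irreducible general fibers. So $(\psi,\pi)$ has degree one, and it is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\delta_X\geq4$, we apply Theorem \ref{codim}. Otherwise $X\cong Z\times Y$ as in Proposition \ref{product}, and $Z$ has no small elementary contraction. If $Z$ were a product of surfaces, one of them would have $\rho\geq5$, giving $\delta_X\geq4$. So $Z$ is the blow-up of a cubic along eight planes, by Theorem \ref{known}.
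\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Applying Theorem \ref{main} repeatedly, we write $X$ as a product of del Pezzo surfaces, of $4$-folds with $\rho=9$, and of a Fano variety $T$ of dimension $t\geq0$ with $\rho_T\leq2t$. This gives $(a)$, $(b)$, and $(c)$ for $n$ even. If $n$ is odd, so is $t$. Then either $T\cong\pr^1$, or $t\geq3$ and $2t<(9t-7)/2$, which completes $(c)$.
\end{proof}

\end{document}
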